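\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\newcommand{\TT}{\mathcal T}
\newcommand{\JJ}{\mathcal J}
\newcommand{\ve}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mlemma}[theorem]{Main Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[An $\ve^2$-theorem for measurable maps]{An $\ve^2$-theorem for measurable maps in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a rectifiability criterion of Carleson type for an arbitrary locally integrable map on $\R^d$. It uses only the mean and the first moment of the map on balls. The doubling points where the normalized mean is square Dini and the normalized first moment has rank $k$, uniformly at small scales, form a $(d-k)$-rectifiable set. No topology, equation or limiting shape is assumed. The criterion fails if Gaussian averages replace averages on balls, even for two-sided corkscrew sets in the plane.
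\end{abstract}

\maketitle

\section{Introduction}

Carleson's $\ve^2$-conjecture, proved by Jaye, Tolsa and Villa \cite{JTV}, identifies almost all tangent points of a Jordan curve by a square function that measures how far the curve is from cutting circles into two halves. Fleschler, Tolsa and Villa \cite{FTV} extended the rectifiability statement to pairs of Borel sets in $\R^d$. Both proofs first use the full strength of the coefficients to show that the sets look like two half-spaces. They then linearize a radial average about that configuration, within the scheme of David--Semmes \cite{DS} and L\'eger \cite{Le}. The work of Naber and Valtorta \cite{NV} on singular sets also starts from a rigid model, namely the cone supplied by a monotonicity formula. Casey, Tolsa and Villa \cite{CTV} ask for an analogue of the $\ve^2$-theorem in higher codimension, and they point to the rigidity step as the main obstacle.

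In this paper we show that this step can be dispensed with. Fix integers $n,k\geq1$ and put $d=n+k$. For $f\in L^1_{\rm loc}(\R^d;\R^m)$ let
\begin{gather*}
N(x,r)=\fint_{B(x,r)}|f|,\qquad a(x,r)=\frac1{N(x,r)}\Big|\fint_{B(x,r)}f\Big|,\\
b(x,r)=\fint_{B(x,r)}f(y)\otimes\frac{y-x}r\,dy,
\end{gather*}
with $a=0$ when $N=0$. Thus $b(x,r)$ is an $m\times d$ matrix. We write $\sigma_k$ for the $k$-th largest singular value. A set is called $n$-rectifiable if countably many Lipschitz images of $\R^n$ cover $\HH^n$-almost all of it.

\begin{theorem}\label{main}
Let $f\in L^1_{\rm loc}(\R^d;\R^m)$. Let $G$ be the set of points $x$ in the support of $f$ such that
\[
\limsup_{r\to0}\frac{N(x,2r)}{N(x,r)}<\infty,\qquad
\liminf_{r\to0}\frac{\sigma_k(b(x,r))}{N(x,r)}>0,\qquad
\int_0^1a(x,r)^2\,\frac{dr}r<\infty .
\]
Then $G$ is $n$-rectifiable.
\end{theorem}

One may read this as an implicit function theorem for measurable maps. The mean takes the place of the value $f(x)$, and the first moment takes the place of the derivative. The statement is already new for $f=\one_\Omega-\one_{\R^d\setminus\Omega}$.

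\begin{coro}\label{sets}
Let $\Omega\subset\R^d$ be measurable, and let $c(x,r)$ be the centroid of $\Omega\cap B(x,r)$. The set of points $x$ where
\[
\int_0^1\Big(\frac{|\Omega\cap B(x,r)|}{|B(x,r)|}-\frac12\Big)^2\,\frac{dr}r<\infty
\quad\text{and}\quad
\liminf_{r\to0}\frac{|c(x,r)-x|}r>0
\]
is $(d-1)$-rectifiable. At $\HH^{d-1}$-almost every such point, the direction of $c(x,r)-x$ converges, as $r\to0$, to a unit normal of this set.
\end{coro}

Here $\Omega$ need not be close to a half-space at any scale. When closeness to a model is known, even without a rate, the condition on the first moment can be dropped. This gives one answer to the question in \cite{CTV}. For a Borel map $f:\R^d\to\R^k$ with $|f|\leq1$, set
\[
\ve(x,r)=\inf_T\fint_{\partial B(x,r)}\Big|f(y)-\frac{T(y-x)}{|T(y-x)|}\Big|\,d\HH^{d-1}(y),
\]
where $T$ ranges over the linear maps $\R^d\to\R^k$ with $TT^*=I$.

\begin{coro}\label{eps}
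For such $f$, the set where $\int_0^1\ve(x,r)^2\frac{dr}r<\infty$ is $n$-rectifiable. So is the larger set where $\fint_0^r\ve(x,t)\,dt\to0$ as $r\to0$ and $\int_0^1a(x,r)^2\frac{dr}r<\infty$.
\end{coro}

For $k=1$ and $f=\one_{\Omega^+}-\one_{\Omega^-}$, the first assertion is Theorem A of \cite{FTV}, which contains the rectifiability part of \cite{JTV}. Our proof uses neither result.

The geometric statement behind Theorem \ref{main} is Theorem \ref{geom} below. It also gives a stratification theorem in which no equation appears. Write $r_j=2^{-j}$ and $f_{x,j}(z)=f(x+r_jz)$.

\begin{coro}\label{strata}
Let $f\in L^\infty(\R^d;\R^m)$. Let $S$ be the set of points $x$ such that
\begin{enumerate}
\item $\sum_{j\geq0}|\langle f_{x,j}-f_{x,j+1},\vphi\rangle|^2<\infty$ for every Schwartz function $\vphi$, and
\item no weak-$*$ limit point of $(f_{x,j})_{j\geq0}$ is invariant under the translations of an $(n+1)$-dimensional subspace.
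\end{enumerate}
Then $S$ is $n$-rectifiable.
\end{coro}

For a stationary harmonic map from a Euclidean domain to a compact manifold, (1) follows from the monotonicity formula. One thus recovers the rectifiability of the singular strata proved in \cite{NV}, though not the volume estimates obtained there. For general functions, Del Nin \cite{DN} proved that the set where the blow-ups converge to a nonconstant limit is $(d-1)$-rectifiable. None of the results above assumes that blow-ups converge.

It would be natural to expect that any reasonable radial average could replace the mean on balls. This is not so. Consider the Gaussian coefficient of \cite{JTV},
\[
\alpha^+(x,r)=\Big|\frac\pi2-\frac1{r^2}\int_\Omega e^{-|y-x|^2/r^2}\,dy\Big| .
\]

\begin{theorem}\label{gauss}
There are a two-sided corkscrew open set $\Omega\subset\R^2$ and a compact set $\Gamma\subset\partial\Omega$, not of $\sigma$-finite length, such that
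\[
\sup_{x\in\Gamma}\int_0^1\alpha^+(x,r)^2\,\frac{dr}r<\infty
\quad\text{and}\quad
\inf_{x\in\Gamma}\,\liminf_{r\to0}\frac{|c(x,r)-x|}r>0 .
\]
\end{theorem}

The difference between the two averages is the basis of our proof. Superpositions of balls include radial kernels whose Fourier transform has compact support. Hence, at every scale, $G$ lies near a regular zero set of a \emph{band-limited} function. By Bernstein's inequality, if such a zero set is within distance $\beta$ of a plane, then its curvature is $O(\beta)$, with no logarithmic loss. This linear bound gives an improvement of flatness (Lemma \ref{decay}), which replaces the linearization about a half-space. The gaps in $G$ produce errors, and we control these by a Marcinkiewicz integral with an exponent below one (Lemma \ref{marc}).

The closest precedent we know for this use of Fourier support is the recent paper of Tolsa and Wang \cite{TW}. They compare radial averages of a Lipschitz domain with Littlewood--Paley pieces of its boundary graph. The plan of bounding the set of large slope by an $L^2$ estimate comes from \cite{DS,Le}.

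Our results have two limitations. First, true tangents in the sense of \cite{JTV} need not exist in Corollary \ref{sets}, since one can add small mirror-symmetric bubbles along a hyperplane at all scales. Second, we do not know whether the two-sided corkscrew condition can replace the condition on the centroid there.

\section{Preliminaries}

\subsection{Constants and notation}
We write $X\lesssim Y$ if $X\leq CY$. In Sections \ref{s:flat}--\ref{s:graph} the constants depend only on $d$ and on the parameter $\Lambda$ of Definition \ref{adm}. Balls are open. We denote by $\Pi$ and $\Pi^\perp$ the projections of $\R^d=\R^n\times\R^k$ onto the two factors, and by $\partial_\perp$ the differential in the last $k$ variables.

An open set $\Omega$ is a two-sided corkscrew set if, for some $c>0$, every ball $B(x,r)$ with $x\in\partial\Omega$ and $r<\diam\Omega$ contains a ball of radius $cr$ in $\Omega$ and another in $\R^d\setminus\overline\Omega$.

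\subsection{Band-limited functions}
Let $v$ be bounded with $\supp\widehat v\subset B(0,\Lambda)$. Then $v=v*\vphi$ for a Schwartz function $\vphi$ depending only on $\Lambda$. Therefore, for all $i,P\geq0$,
\begin{equation}\label{bern}
|\nabla^iv(p)|\leq C_{i,P,\Lambda}\int\frac{|v(q)|}{(1+|p-q|)^P}\,dq .
\end{equation}
In particular $\|\nabla^iv\|_\infty\lesssim\|v\|_\infty$. If $L$ is an affine map, then $v\circ L$ is again band-limited, with $\Lambda$ replaced by $\|\nabla L\|\Lambda$.

Suppose that $\widehat{g_i}$ is supported in $\{C^{-1}2^i\leq|\xi|\leq C2^i\}$. Then
\begin{equation}\label{max}
\Big\|\sup_{j\leq j'}\Big|\sum_{j\leq i<j'}g_i\Big|\Big\|_2^2\lesssim\sum_i\|g_i\|_2^2 .
\end{equation}
To see this, split the indices into boundedly many progressions along which the annuli are well separated. In each progression, a partial sum is a difference of two smooth averages of the full sum. So Plancherel's theorem and the Hardy--Littlewood maximal theorem apply.

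\section{Band-limited square functions}

\begin{definition}\label{adm}
Let $\Lambda\geq2$ and $0<\eta<1$. A set $E\subset\R^d$ is \emph{$(\Lambda,\eta)$-admissible} if there are functions $a_j:E\to[0,\infty)$, $j\in\Z$, with the following properties.
\begin{enumerate}
\item $\sum_ja_j(y)^2\leq\eta^2$ for all $y\in E$.
\item Whenever $x,x'\in E$ and $r_{j+1}<|x-x'|\leq r_j$, there is $u:\R^d\to\R^k$ such that $|u|\leq a_j$ on $E$ and
\begin{equation}\label{model}
\|u\|_\infty\leq1,\qquad\supp\widehat u\subset B(0,\Lambda/r_j),\qquad\sigma_k(r_j\nabla u(x))\geq1/\Lambda .
\end{equation}
\end{enumerate}
We call $u$ a \emph{model} for $E$ at $(x,r_j)$.
\end{definition}

Admissibility is preserved by passing to subsets, by isometries and by dyadic dilations. No measurability is required.

Let $f\in L^1(\R^d;\R^m)$ and $M\geq2$. We say that $(x,r)$ is \emph{$M$-regular} if $0<N(x,2s)\leq MN(x,s)$ for all $s>0$, and there is a radial function $h$, supported in $B(0,M)$, with $\|h\|_{C^2}\leq M$ and
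\begin{equation}\label{reg}
\sigma_k\Big(\int f(x+rz)\otimes\nabla h(z)\,dz\Big)\geq\frac{N(x,r)}M .
\end{equation}

\begin{lemma}\label{kernel}
There is $\Lambda=\Lambda(d,M)$ with the following property. If $(x,r_j)$ is $M$-regular, then some $u$ satisfies \eqref{model} and
\begin{equation}\label{aj}
|u(y)|\leq a_j(y):=\int_0^\infty a(y,sr_j)\,\frac{ds}{(1+s)^2}\quad\text{for all }y\in\R^d .
\end{equation}
\end{lemma}

\begin{proof}
Normalize so that $x=0$, $r_j=1$ and $N(0,1)=1$. Constants may depend on $M$. By doubling, $\int_{B(0,s)}|f|\lesssim(1+s)^P$ with $P=d+\log_2M$.

Fix a radial Schwartz function $\vphi$ with integral one whose Fourier transform is nonnegative and compactly supported. Let $\psi=h*\delta^{-d}\vphi(\cdot/\delta)$. Since $\nabla h$ is Lipschitz with compact support,
\[
|\nabla\psi(z)-\nabla h(z)|\lesssim\delta(1+|z|)^{-P-1}.
\]
So for some $\delta=\delta(d,M)$, the band-limited map $U=\psi*f$ satisfies $\sigma_k(\nabla U(0))\geq1/(2M)$.

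Write $\psi(z)=\Psi(|z|)$. Then $U(y)=-\int_0^\infty\Psi'(s)\int_{B(y,s)}f\,ds$. As $\Psi'$ decays rapidly,
\[
|U(y)|\leq\int_0^\infty|\Psi'(s)|\,a(y,s)\int_{B(0,|y|+s)}|f|\;ds\lesssim(1+|y|)^Pa_j(y).
\]
Choose a linear map $Q:\R^m\to\R^k$ of norm one with $\sigma_k(Q\nabla U(0))=\sigma_k(\nabla U(0))$, and put $u=c\,\vphi\,QU$ with $c$ small. Since $\vphi(0)>0$, $\nabla\vphi(0)=0$ and $a_j\leq1$, this map has the required properties.
\end{proof}

\begin{lemma}\label{split}
Suppose that $\int_0^1a(x,r)^2\frac{dr}r<\infty$ for all $x\in E$. Suppose also that $(x,r_j)$ is $M$-regular whenever $x,x'\in E$ and $r_{j+1}<|x-x'|\leq r_j\leq1/M$. Then, for every $\eta$, the set $E$ is a countable union of $(\Lambda(d,M),\eta)$-admissible sets.
\end{lemma}

\begin{proof}
For $y\in E$, the Cauchy--Schwarz inequality and the bound $a\leq1$ give
\[
\sum_{j\geq0}a_j(y)^2\leq\int_0^\infty a(y,t)^2\sum_{j\geq0}\frac{t/r_j}{(1+t/r_j)^2}\,\frac{dt}t\lesssim1+\int_0^1a(y,t)^2\,\frac{dt}t<\infty .
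\]
So $E$ is the union of the sets $\{y\in E:\sum_{j\geq j_0}a_j(y)^2\leq\eta^2\}$ with $r_{j_0}\leq1/M$. Split each of them into pieces of diameter at most $r_{j_0}$. These pieces are admissible by Lemma \ref{kernel}, once we replace $a_j$ by $0$ for $j<j_0$.
\end{proof}

\section{The two main lemmas and the proof of the main theorem}

\begin{theorem}\label{geom}
For every $\Lambda$ there is $\eta=\eta(d,\Lambda)>0$ such that every bounded $(\Lambda,\eta)$-admissible set $E$ is $n$-rectifiable and satisfies $\HH^n(E)\leq C(d,\Lambda)(\diam E)^n$.
\end{theorem}

The first main lemma cuts an admissible set into flat pieces, at a cost that does not depend on the flatness required.

\begin{mlemma}\label{ml1}
There is $C_1=C_1(d,\Lambda)$ such that, for each $\kappa\in(0,1)$, the following holds if $\eta$ is small enough. Every $(\Lambda,\eta)$-admissible set $E$ with $0<\diam E<\infty$ is a finite union of sets $E_l\subset B(x_l,\rho)$, where $\rho$ is a power of $2$, such that $\sum_l\rho^n\leq C_1(\diam E)^n$ and each $E_l$ lies within $\kappa\rho$ of an $n$-plane through $x_l$.
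\end{mlemma}

The second one places most of a flat piece on a Lipschitz graph.

\begin{mlemma}\label{ml2}
Given $\Lambda$ and $\theta>0$, there are $\kappa,\eta>0$ such that the following holds. Let $E\subset B(0,1)$ be $(\Lambda,\eta)$-admissible, with $|\Pi^\perp x|\leq\kappa$ for all $x\in E$. Then $E$ is covered by the graph of a $1$-Lipschitz map $\R^n\to\R^k$ and countably many balls $B_i$ with $\sum_i(\diam B_i)^n\leq\theta$.
\end{mlemma}

\begin{proof}[Proof of Theorem \ref{geom}]
Take $\theta=1/(2C_1)$, and apply Main Lemma \ref{ml2} to each rescaled piece $E_l$. We find that $E$ is covered by pieces of Lipschitz graphs of total measure $\lesssim(\diam E)^n$, together with countably many sets $E'\subset E$ such that
\[
\sum(\diam E')^n\leq\tfrac12(\diam E)^n.
\]
The sets $E'$ are admissible, so we can iterate. The measures of the graphs form a geometric series. The points never covered by a graph form a set of zero Hausdorff content, and hence of zero $\HH^n$-measure.
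\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The statement is local, so we may assume $f\in L^1$. Then $G$ is the union, over integers $M_0\geq2$, of the sets $E$ of those $x\in G$ such that
\[
N(x,2s)\leq M_0N(x,s)\ \text{ for all }s,\qquad\sigma_k(b(x,s))\geq\frac{N(x,s)}{M_0}\ \text{ for }s\leq\frac1{M_0}.
\]
Fix $x\in E$ and $r\leq1/M_0$. Divide $[1/2,1]$ into $L$ equal intervals. For one of them, say $[t,t']$, we have
\[
\int_{t\leq|z|\leq t'}|f(x+rz)|\,dz\lesssim\frac{N(x,r)}L .
\]
Take a compactly supported radial $h$ with $\nabla h(z)=\chi(|z|)z$, where $0\leq\chi\leq1$ is a standard cutoff equal to $1$ on $[0,t]$ and to $0$ beyond $t'$. Then
\[
\int f(x+rz)\otimes\nabla h(z)\,dz=|B(0,1)|\,t^{d+1}b(x,tr)+O\big(N(x,r)/L\big).
\]
Since $N(x,tr)\geq2^{-d}N(x,r)/M_0$, a large $L=L(d,M_0)$ shows that $(x,r)$ is $M$-regular for some $M=M(d,M_0)\geq M_0$. Lemma \ref{split} and Theorem \ref{geom} complete the proof.
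\end{proof}

\part*{Part I: Proofs of the main lemmas}

\section{Decomposition into flat pieces}\label{s:flat}

\begin{proof}[Proof of Main Lemma \ref{ml1}]
Let $R=\diam E$. For each $x\in E$ there is $x'\in E$ with $|x-x'|\geq R/3$, so there is a model $u$ at $x$ at a scale comparable to $R$. If $c$ is small, then $\sigma_k(R\nabla u)\gtrsim1$ on $B(x,cR)$. Boundedly many such balls cover $E$, so it suffices to decompose $E_x=E\cap B(x,cR)$.

Let $y,y'\in E_x$ and $z\in\{x,y\}$. Since $|u|\leq\eta$ on $E$, Taylor's formula gives
\begin{equation}\label{tay}
\dist\big(y'-y,\ker\nabla u(z)\big)\lesssim\eta R+\frac{(|y'-y|+|y-z|)\,|y'-y|}R .
\end{equation}
Let $\rho$ be a power of $2$ comparable to a small multiple of $\kappa R$, and assume that $\eta$ is much smaller than $\kappa\rho/R$. Let $\{x_l\}$ be a maximal $\rho$-separated subset of $E_x$.

If $c$ is small, \eqref{tay} with $z=x$ shows that the projections of the $x_l$ onto $\ker\nabla u(x)$ are $\rho/2$-separated. Hence there are $\lesssim(R/\rho)^n$ of them. With $z=y=x_l$, \eqref{tay} shows that $E_x\cap B(x_l,\rho)$ lies within $\kappa\rho$ of $x_l+\ker\nabla u(x_l)$.
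\end{proof}

\section{Band-limited functions on Lipschitz graphs}\label{s:lip}

Throughout this section $E\subset B(0,1)$ is $(\Lambda,\eta)$-admissible with $\eta$ small. We are given a nonempty subset $Y\subset E$ that lies on the graph of a $1$-Lipschitz map $A:\R^n\to\R^k$. Put $D(p)=\dist(p,\Pi Y)$.

\subsection{The error terms}
For $j\geq0$ and $p\in\R^n$ define
\[
\delta_j(p)=\min\Big(1,\frac{D(p)}{r_j}\Big),\qquad
\tilde a_j(p)=\one_{B(0,2)}(p)\inf_{y\in Y}\Big(a_j(y)+\frac{|p-\Pi y|-D(p)}{r_j}\Big).
\]
For $j<0$ put $\delta_j=1$ and $\tilde a_j=0$. These are nonnegative Borel functions. By testing with points $y$ for which $|p-\Pi y|$ approaches $D(p)$, we see that
\begin{equation}\label{atilde}
\sum_j\tilde a_j^2\leq\eta^2\,\one_{B(0,2)} .
\end{equation}
Let $e_j=\tilde a_j+\delta_j$. A model $u$ at scale $r_j$ is bounded by $1$ and has Lipschitz constant $\lesssim1/r_j$. Therefore
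\begin{equation}\label{ongraph}
|u(p,A(p))|\lesssim e_j(p)\quad\text{for all }p\in\R^n .
\end{equation}
Set $w_j(p)=r_j^{-n}(1+|p|/r_j)^{-2n-3}$ and
\[
e_j^*=w_j*e_j,\qquad\beta_j(p)=\min_{\ell\text{ affine}}\frac{(w_j*|A-\ell|)(p)}{r_j}.
\]
We have $\beta_j\lesssim1$. A minimizer $\ell$ satisfies $|\nabla\ell|\lesssim1$ and $|\ell(p)-A(p)|\lesssim r_j$.

\subsection{Improvement of flatness}

\begin{lemma}\label{local}
There are $c_0,c_1\in(0,1)$ such that the following holds. Suppose that $e_j^*(p)\leq c_0$, and let $\ell$ be a minimizer for $\beta_j(p)$. Then there is a smooth map $g:B(p,c_1r_j)\to\R^k$ such that, on this ball,
\begin{gather}
|A-g|\lesssim r_je_j,\label{l1}\\
r_j^{-1}|g-\ell|+|\nabla g-\nabla\ell|+r_j|\nabla^2g|\lesssim\beta_j(p)+e_j^*(p).\label{l2}
\end{gather}
Moreover,
\begin{equation}\label{l3}
|\Pi^\perp y-g(\Pi y)|\lesssim\eta r_j\quad\text{for all }y\in E\cap B\big((p,A(p)),c_1r_j\big).
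\end{equation}
\end{lemma}

\begin{proof}
If $c_0$ is small, then $j\geq0$. Translate and rescale so that $p=0$, $A(0)=0$ and $r_j=1$. Write $\beta=\beta_j(p)$, $e=e_j^*(p)$ and $\omega=c_0^{1/(n+1)}$.

Since $D$ is Lipschitz and $e\leq c_0$, we have $D\lesssim\omega$ on $B(0,2)$. So there are $x,x'\in Y$ with $|x|\lesssim\omega$ and $1/2<|x-x'|\leq1$. Let $u$ be a model for $E$ at $(x,1)$. Then $\sigma_k(\nabla u(0))\geq1/(2\Lambda)$. The function $q\mapsto u(q,A(q))$ is Lipschitz, so by \eqref{ongraph} it is $O(\omega)$ on $B(0,1)$.

We first check that $\partial_\perp u(0)$ is invertible. Let $t=\sqrt\omega$, and let $W$ be the matrix with columns $A(t\mathbf e_i)/t$, $1\leq i\leq n$. Then $\|W\|\leq\sqrt n$. Taylor's formula at the points $(t\mathbf e_i,A(t\mathbf e_i))$ gives
\[
\nabla u(0)=\partial_\perp u(0)\,[-W,\ I]+O(\sqrt\omega).
\]
Hence $\sigma:=\sigma_k(\partial_\perp u(0))\gtrsim1$, provided $c_0$ is small.

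Choose constants $c_2$ and then $c_1\leq c_2/2$ small, so that
\[
\|\partial_\perp u-\partial_\perp u(0)\|\leq\sigma/2\quad\text{on }Z=B(0,c_1)\times B(0,c_2).
\]
For $c_1$ and $c_0$ small, the implicit function theorem shows that $Z\cap\{u=0\}$ is the graph of a map $g$ on $B(0,c_1)$ with $\|g\|_{C^2}\lesssim1$. Also $|z-g(q)|\lesssim|u(q,z)|$ for $(q,z)\in Z$. Together with \eqref{ongraph} this gives \eqref{l1}. Together with $|u|\leq\eta$ on $E$ it gives \eqref{l3}.

It remains to prove \eqref{l2}. This is trivial unless $\beta$ is small. In that case $A-\ell$ is uniformly small on $B(0,1)$, so the graph of $\ell$ over $B(0,c_1)$ lies in $Z$. The function $v(q)=u(q,\ell(q))$ is band-limited on $\R^n$, and $|v|\lesssim e_j+|A-\ell|$ everywhere. By \eqref{bern},
\[
\|v\|_{C^2(B(0,1))}\lesssim e+\beta .
\]
On $B(0,c_1)$ we have $v=H(\ell-g)$, where
\[
H(q)=\int_0^1\partial_\perp u\big(q,g(q)+s(\ell(q)-g(q))\big)\,ds .
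\]
This matrix is within $\sigma/2$ of $\partial_\perp u(0)$ and has bounded $C^2$ norm. So $\|H^{-1}\|_{C^2}\lesssim1$, and \eqref{l2} follows from $\ell-g=H^{-1}v$.
\end{proof}

\begin{lemma}\label{decay}
There is an integer $s=s(d,\Lambda)\geq1$ such that $\beta_{j+s}\leq\frac12\beta_j+Ce_j^*$ everywhere, for all $j\in\Z$.
\end{lemma}

\begin{proof}
Since $\beta_{j+s}\lesssim1$, we may assume $e_j^*(p)\leq c_0$. Normalize as above, and let $\ell'(q)=g(0)+\nabla g(0)q$. By Lemma \ref{local},
\begin{equation}\label{tang}
|A-\ell'|(q)\lesssim e_j(q)+(\beta+e)|q|^2\quad\text{for }|q|<c_1,
\end{equation}
while $|A-\ell'|(q)\lesssim|A-\ell|(q)+(\beta+e)|q|$ for $|q|\geq c_1$.

Let $\tau=2^{-s}$. Then $w_{j+s}\leq\tau^{-n}w_j$ everywhere, and $w_{j+s}\lesssim\tau^{n+3}w_j$ for $|q|\geq c_1$. Integrating the two bounds against $w_{j+s}$ gives
\[
\tau\beta_{j+s}(p)\lesssim\tau^{-n}e+\tau^2(\beta+e),
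\]
with a constant independent of $s$. It suffices to take $s$ large.
\end{proof}

We now separate the contribution of the square function from that of the gaps in $\Pi Y$. Put
\[
U_j=\sum_{i\leq j}2^{-(j-i)/s}\,w_i*\tilde a_i,\qquad V_j=\sum_{i\leq j}2^{-(j-i)/s}\,w_i*\delta_i .
\]
Iterating Lemma \ref{decay} and using \eqref{atilde}, we obtain
\begin{equation}\label{UV}
\beta_j+e_j^*\lesssim U_j+V_j,\qquad U_j\lesssim\eta,\qquad\sum_j\|U_j\|_2^2\lesssim\eta^2 .
\end{equation}

\subsection{The gaps}
Let $\gamma=\frac{2n+1}{2n+2}$. It is important that $\gamma<1$.

\begin{lemma}\label{marc}
The function $\JJ(p)=\sum_{j\geq0,\ r_j\geq D(p)}V_j(p)^\gamma$ satisfies $\int_{\R^n}\JJ\lesssim1$.
\end{lemma}

\begin{proof}
The function $\JJ$ vanishes for $|p|>2$. By the subadditivity of $t\mapsto t^\gamma$,
\[
\JJ(p)\lesssim1+\sum_{i\geq0,\ r_i\geq D(p)}(w_i*\delta_i)(p)^\gamma .
\]
For $|p|\leq2$, the region $|q|\geq4$ contributes $O(r_i)$ to $w_i*\delta_i(p)$, which is harmless. Cover the rest of $\{D>0\}$ by Whitney cubes $Q$, with centres $q_Q$ and side lengths $\ell_Q$ comparable to $D$ on $Q$. Then $\sum_Q\ell_Q^n\lesssim1$.

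Put $t=\ell_Q/r_i$. If $D(p)\leq r_i$ and $q\in Q$, then $r_i+|p-q|\geq D(q)\gtrsim\ell_Q$. Hence
\[
\int_Qw_i(p-q)\,\delta_i(q)\,dq\lesssim t^{n+1}\Big(1+t+\frac{|p-q_Q|}{r_i}\Big)^{-2n-3}.
\]
Now $\gamma(n+1)=n+\frac12$ and $\gamma(2n+3)\geq n+1$. So the integral in $p$ of the $\gamma$-th power of the right-hand side is
\[
\lesssim r_i^n\,\frac{t^{n+1/2}}{1+t}=\ell_Q^n\,\frac{t^{1/2}}{1+t}.
\]
We conclude by summing first over $i$ and then over $Q$.
\end{proof}

\subsection{The slopes}
Fix a real Schwartz function $\phi$ on $\R^n$ whose Fourier transform has compact support and equals $1$ near the origin. Let $\phi_j=r_j^{-n}\phi(\cdot/r_j)$ and $S_j=\phi_j*\nabla A$. Then $|S_j|\lesssim1$, and for every affine $\ell$,
\begin{equation}\label{Sl}
|S_j-\nabla\ell|\lesssim r_j^{-1}\,w_j*|A-\ell| .
\end{equation}
Of the next two estimates, the first is for long ranges of scales with small gaps. The second allows us to cross a short range of scales with large gaps.

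\begin{lemma}\label{slopes}
There is a function $\TT$ with $\|\TT\|_2\lesssim\eta$ such that, for all $0\leq j\leq j'$ and almost everywhere,
\begin{align}
|S_{j'}-S_j|&\lesssim\TT+\sum_{j\leq i<j'}V_i,\label{s1}\\
|S_{j'}-S_j|&\lesssim V_j+V_{j'}+2^{j'-j}\eta .\label{s2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{Sl} and \eqref{UV}, $|S_{i+1}-S_i|\lesssim\beta_i\lesssim U_i+V_i$. Write $S_{i+1}-S_i=g_i+h_i$ with $|g_i|\lesssim U_i$ and $|h_i|\lesssim V_i$. There is a Schwartz function $\zeta$, with Fourier transform supported in an annulus, whose dilates $\zeta_i$ satisfy $\zeta_i*(\phi_{i+1}-\phi_i)=\phi_{i+1}-\phi_i$. Thus
\[
S_{i+1}-S_i=\zeta_i*g_i+\zeta_i*h_i .
\]
Since $w_i*w_l\lesssim w_l$ for $l\leq i$, we have $|\zeta_i*h_i|\lesssim V_i$. So \eqref{s1} holds with
\[
\TT=\sup_{0\leq j\leq j'}\Big|\sum_{j\leq i<j'}\zeta_i*g_i\Big|,
\]
and $\|\TT\|_2\lesssim\eta$ by \eqref{max} and \eqref{UV}.

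Estimate \eqref{s2} is trivial at $p$ unless $V_j(p)$ and $V_{j'}(p)$ are both small. In that case Lemma \ref{local} applies at $(p,j)$. Normalize as before and put $\tau=2^{j-j'}$. Since $V_{j'}(p)$ is small, $D\leq\tau$ on $B(0,\tau)$, and therefore $e_j\leq\eta+\tau\delta_{j'}$ there. By \eqref{tang} and \eqref{UV},
\[
\frac1\tau\fint_{B(0,c_1\tau)}|A-\ell'|\lesssim\frac\eta\tau+V_{j'}(p)+V_j(p).
\]
A minimizer $\ell''$ for $\beta_{j'}(p)$ obeys the same bound, by \eqref{UV}. Hence so does $|\nabla\ell'-\nabla\ell''|$. Finally, \eqref{Sl} and \eqref{l2} give
\[
|S_j(p)-\nabla\ell'|\lesssim\eta+V_j(p),\qquad|S_{j'}(p)-\nabla\ell''|\lesssim\eta+V_{j'}(p).\qedhere
\]
\end{proof}

\section{Construction of the Lipschitz graph}\label{s:graph}

\begin{proof}[Proof of Main Lemma \ref{ml2}]
We may assume $E\neq\varnothing$. Call a pair $x,y\in E$ \emph{steep} if $|\Pi^\perp(x-y)|>|\Pi(x-y)|$. Let $\rho(x)$ be the supremum of $|x-y|$ over steep pairs $x,y$, with $\rho(x)=0$ if there are none. Then $\rho\leq3\kappa$.

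By the $5r$-covering lemma there are points $x_i\in E$, with $\rho_i=\rho(x_i)>0$, such that the balls $B(x_i,\rho_i)$ are disjoint and the balls $B_i=B(x_i,5\rho_i)$ cover $\{\rho>0\}$. The set $Y=\{\rho=0\}\cup\{x_i\}_i$ contains no steep pair. By Kirszbraun's theorem it lies on the graph of a $1$-Lipschitz map $A$. After composing with the nearest point projection onto $\overline{B(0,\kappa)}$, we may assume $|A|\leq\kappa$. It remains to bound $\sum_i\rho_i^n$.

We use the notation of Section \ref{s:lip}. The parameters are chosen in this order: $K\geq1$ large, $\lambda$ small, $L=\lceil K\lambda^{-\gamma}\rceil$, then $\epsilon$ and $\kappa$ small, and finally $\eta$ small. The balls $B(\Pi x_i,\rho_i/2)\subset\R^n$ are disjoint. We claim that almost every point $p$ of these balls satisfies $\JJ(p)>K$ or $\TT(p)>\epsilon$. Given this, Lemmas \ref{marc} and \ref{slopes} yield
\[
\sum_i\rho_i^n\lesssim\frac1K+\frac{\eta^2}{\epsilon^2},
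\]
which proves the lemma.

Suppose then that $p\in B(\Pi x_i,\rho_i/2)$, that \eqref{s1} and \eqref{s2} hold at $p$, and that $\JJ(p)\leq K$ and $\TT(p)\leq\epsilon$. Let $J$ be the largest integer with $c_1r_J\geq3\rho_i$. Then $J$ is large when $\kappa$ is small, and $r_J\geq D(p)$. Call $j\in[0,J]$ \emph{good} if $V_j(p)\leq\lambda$. At most $L$ indices are not good, and
\begin{equation}\label{good}
\sum_{j\text{ good}}V_j(p)\leq K\lambda^{1-\gamma}.
\end{equation}
Let $j_0$ and $j_1$ be the first and last good indices, so that $j_0\leq L$ and $j_1\geq J-L$. By \eqref{Sl} with $\ell=0$, we have $|S_{j_0}(p)|\lesssim2^L\kappa$.

The good indices form at most $L+1$ runs of consecutive integers. Apply \eqref{s1} within each run, and \eqref{s2} from the end of each run to the start of the next. With \eqref{good}, this gives
\[
|S_{j_1}(p)|\lesssim2^L\kappa+(L+1)(\epsilon+2^L\eta)+K\lambda^{1-\gamma}.
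\]
Because $\gamma<1$, our choice of parameters makes the right-hand side as small as we wish.

Since $j_1$ is good, Lemma \ref{local} applies at $(p,j_1)$. By \eqref{l2}, \eqref{UV} and \eqref{Sl}, the resulting map $g$ satisfies $|\nabla g|\leq1/2$. Choose $y\in E$ such that the pair $x_i,y$ is steep and $\rho_i/2<|x_i-y|\leq\rho_i$. Both points lie within $2\rho_i$ of $(p,A(p))$. So \eqref{l3} gives
\[
|\Pi^\perp(x_i-y)|\leq\tfrac12|\Pi(x_i-y)|+C\eta r_{j_1}.
\]
As the pair is steep, it follows that $\rho_i\lesssim\eta r_{j_1}\lesssim2^L\eta\rho_i$. This is false for $\eta$ small, and the claim is proved.
\end{proof}

\part*{Part II: Consequences and a counterexample}

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{sets}]
Take $f=\one_\Omega-\one_{\R^d\setminus\Omega}$ and $k=1$. Then $N=1$, and $a(x,r)$ is Lipschitz in $\log r$. So $a(x,r)\to0$ wherever the square function is finite. At such points
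\[
b(x,r)=(1+o(1))\,\frac{c(x,r)-x}r .
\]
Rectifiability now follows from Theorem \ref{main}.

The set in question is Borel. By Egorov's theorem it is, up to a null set, a countable union of rectifiable Borel sets $E$ of finite measure on which $a(\cdot,r)\to0$ uniformly. At almost every $x\in E$, the measure $\HH^{d-1}$ on $(E-x)/r$ converges weakly to $\HH^{d-1}$ on the tangent plane $V$; see \cite{Ma}.

Let $g$ be a weak-$*$ limit of $f(x+r\,\cdot)$ along a sequence $r\to0$. Every point of $V$ is a limit of points of $(E-x)/r$, so $g$ has mean zero on all balls centred on $V$. Hence $g*(1-|z|^2)_+$ vanishes on $V$. Differentiating along $V$ shows that $\int_{B(0,1)}g(z)z\,dz$ is orthogonal to $V$. Thus the tangential part of $b(x,r)$ tends to $0$. Since $b(x,r)$ is continuous in $r$ and stays away from $0$, its direction converges.
\end{proof}

\begin{proof}[Proof of Corollary \ref{eps}]
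We may assume that $f$ has compact support. Write $\bar\ve(x,r)=\fint_0^r\ve(x,t)\,dt$. The comparison maps are odd and have modulus one, so
\[
\Big|\fint_{B(x,r)}f\Big|+|1-N(x,r)|\lesssim\bar\ve(x,r).
\]
By Hardy's inequality, the first set in the corollary is therefore contained in the second. At points of the second set, $N(x,r)\to1$, so $N(x,\cdot)$ is doubling at all scales.

By a countable decomposition, Lemma \ref{split} and Theorem \ref{geom}, it now suffices to prove the following claim, in which two given points have been moved to $0$ and $\mathbf e_1$ by a similarity. \emph{There is $M=M(d)$ such that, if $\bar\ve(0,2)+\bar\ve(\mathbf e_1,2)\leq1/M$, then some radial $h$ supported in $B(0,1)$ has $\|h\|_{C^2}\leq M$ and $\sigma_k(\int f\otimes\nabla h)\geq1/M$.}

Suppose that $f_i$ is a counterexample with $M=i$. Let $\Phi(z)=z/|z|$. Choosing from finite nets, we find measurable families $T_i(t)$ and $T_i'(t)$ such that the maps
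\[
F_i(y)=\Phi\big(T_i(|y|)y\big),\qquad F_i'(y)=\Phi\big(T_i'(|y-\mathbf e_1|)(y-\mathbf e_1)\big)
\]
satisfy $f_i-F_i\to0$ and $f_i-F_i'\to0$ in $L^2(B)$, where $B=B(0,1)$. Along a subsequence, all three sequences converge weakly to a map $F$.

We show that $\int_BF_i\cdot F_i'\to\int_B|F|^2$. The maps $\omega\mapsto\Phi(T\omega)$ form a compact subset of $L^2(\mathbb S^{d-1})$. So, with a uniformly small error in $L^2(B)$, we may truncate the expansions of $F_i$ and $F_i'$ in spherical harmonics about $0$ and $\mathbf e_1$ respectively. This leaves integrals of the form
\[
\int_Bc_i(|y|)\,c_i'(|y-\mathbf e_1|)\,K(y)\,dy,
\]
where $K$ is bounded and, along a subsequence, $c_i$ and $c_i'$ converge weak-$*$ in $L^\infty$. The map $y\mapsto(|y|,|y-\mathbf e_1|)$ is a submersion off a line, so it pushes $K\one_B\,dy$ forward to an $L^1$ density on $\R^2$. Also $c_i\otimes c_i'$ converges weak-$*$ to the tensor product of the limits. This proves the asserted convergence.

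Since $F_i\cdot F_i'\to1$ in $L^1(B)$, we get $|F|=1$ almost everywhere, and so $F_i\to F$ strongly. Hence $F(y)=\Phi(T(|y|)y)$, with $T(t)T(t)^*=I$ for almost every $t$. For $h(z)=\Psi(|z|)$ supported in $B$,
\[
\int F\otimes\nabla h=c\int_0^1\Psi'(t)\,T(t)\,t^{d-1}\,dt,\qquad c>0 .
\]
This matrix has rank $k$ if $\Psi'$ is a narrow smooth bump at a Lebesgue point of $T$. The same $h$ then works for $f_i$ when $i$ is large, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{strata}]
Let $\vphi_1,\vphi_2,\dots$ be real band-limited functions that are dense in the real Schwartz class. Put
\[
u_j^L(y)=\big(\langle f_{y,j}-f_{y,j+1},\vphi_l\rangle\big)_{l\leq L}.
\]
This map is bounded by some $C_L$, and its Fourier transform is supported in $B(0,C_L/r_j)$. Let $x\in S$. Hypothesis (1) gives $\sum_{j\geq0}|u_j^L(x)|^2<\infty$ and, for $v\in\R^d$,
\[
r_j\partial_vu_j^L(x)=\big(\langle2f_{x,j+1}-f_{x,j},\partial_v\vphi_l\rangle\big)_{l\leq L}=\big(\langle f_{x,j},\partial_v\vphi_l\rangle\big)_{l\leq L}+o(1).
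\]
If $g$ is a limit point of $(f_{x,j})$, then (2) shows that $v\mapsto(\langle g,\partial_v\vphi_l\rangle)_{l\leq L}$ has rank at least $k$ for large $L$. The limit points form a weak-$*$ compact set. So there is $L=L(x)$ such that $\sigma_k(r_j\nabla u_j^L(x))\geq1/L$ for all $j\geq L$.

On the set where $L(x)=L$, we obtain models by composing $u_j^L/C_L$ with suitable projections onto $\R^k$, and we take $a_j=|u_j^L|/C_L$. We then split this set as in Lemma \ref{split} and apply Theorem \ref{geom}.
\end{proof}

\section{The Gaussian square function}

In this section we prove Theorem \ref{gauss}. For $\Omega\subset\R^2$ put
\[
\GG_\Omega(x,r)=\frac1{r^2}\int(2\one_\Omega(y)-1)\,e^{-|y-x|^2/r^2}\,dy,
\]
so that $|\GG_\Omega|=2\alpha^+$. The idea is to hide a small wave on a line by deforming a row of bubbles placed beside it.

\subsection{A periodic model}
Fix a Jordan domain $D_0$, compactly contained in $B((0,1),10^{-3})$, whose boundary is $C^\infty$ and contains no real-analytic arc. Let $D^*$ be its reflection in the horizontal axis. Given $v\in C^\infty(\partial D_0)$ and a small $\beta>0$, let $D_\beta$ be obtained by moving $\partial D_0$ a distance $\beta v$ along the outer normal. With $\mathcal L=2\pi\Z\times\{0\}$, define
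\[
O_\beta=\Big(\{y_2>\beta\cos y_1\}\setminus(\overline{D_\beta}+\mathcal L)\Big)\cup(D^*+\mathcal L).
\]

\begin{lemma}\label{hide}
For every $\epsilon>0$ there is $v$ such that, for all small $\beta>0$,
\[
\sup_s\int_0^\infty\GG_{O_\beta}\big((s,\beta\cos s),r\big)^2\,\frac{dr}r\leq\epsilon^2\beta^2 .
\]
\end{lemma}

\begin{proof}
Let $X$ be the Banach space of continuous $2\pi$-periodic maps from $\R$ to $L^2((0,\infty),dr/r)$. Put $g_\beta(s,r)=\GG_{O_\beta}((s,\beta\cos s),r)$. This is smooth in $(\beta,s,r)$, and $g_0=0$ by symmetry.

Moreover $|g_\beta|\leq C_v\beta\min(r,1/r)$. For $r\geq1$, this holds because the centre moves by $O(\beta)$ and the set changes by an area $O(\beta)$ per period. For $r\leq1$, compare the graph with its tangent line, and note that the net contribution of the bubbles is $O(\beta e^{-c/r^2})$. By dominated convergence, $g_\beta/\beta\to g'-2Tv$ in $X$. Here $g'$ does not depend on $v$, and
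\[
Tv=\int_{\partial D_0}v(z)K_z\,d\HH^1(z),\qquad K_z(s,r)=\frac1{r^2}\sum_{l\in\mathcal L}e^{-|z+l-(s,0)|^2/r^2}.
\]
So it suffices to show that $T$ has dense range.

Let $\lambda\in X^*$ annihilate the range. The function $W(z)=\lambda(K_z)$ is real-analytic in the upper half-plane and vanishes on $\partial D_0$. Suppose $W\not\equiv0$, and take a point of $\partial D_0$ where the order of vanishing is least. Some derivative of $W$ then vanishes on $\partial D_0$ and has nonzero gradient at that point. This makes $\partial D_0$ analytic nearby, contrary to our choice. Thus $\lambda(K_z)=0$ whenever $z_2>0$.

Integrating against $e^{imz_1}$, we find that $\lambda$ annihilates the functions
\[
e^{ims}\,r^{-1}e^{-m^2r^2/4}\,e^{-z_2^2/r^2},\qquad m\in\Z,\ z_2>0 .
\]
For fixed $m$, the radial factors span a dense subspace of $L^2(dr/r)$, by uniqueness of the Laplace transform. Fej\'er's theorem now gives $\lambda=0$.
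\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorem \ref{gauss}]
Choose triples $(\epsilon_i,v_i,\beta_i)$ as in Lemma \ref{hide}, with $\beta_i\leq10^{-4}$ and with $D_{\beta_i}$ very close to $D_0$ in $C^2$, such that
\[
\sum_i\beta_i^2=\infty,\qquad\sum_i\epsilon_i^2\beta_i^2<\infty .
\]
This is possible: for each $l$, use $\epsilon=2^{-l}$ on a block of indices over which $\sum\beta_i^2\in[1,2]$.

Let $\Omega_0$ be a disc and $\Gamma_0=\partial\Omega_0$. Suppose we have a smooth bounded open set $\Omega_i$ with a distinguished boundary curve $\Gamma_i$ of length $L_i$. Near $\Gamma_i$, use as coordinates the arc length $s$ and the signed distance $t$, positive in $\Omega_i$. Take $\rho=\rho_i$ very small, with $L_i/(2\pi\rho)$ an integer. In the strip $|t|<2\rho$, replace $\Omega_i$ by $\{(s,t)\in\rho\,O_{\beta_i}\}$. This defines $\Omega_{i+1}$, and we let $\Gamma_{i+1}=\{t=\rho\beta_i\cos(s/\rho)\}$.

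Put $\Sigma_i=\sup_{x\in\Gamma_i}\int_0^1\GG_{\Omega_i}(x,r)^2\frac{dr}r$. Let $x\in\Gamma_{i+1}$, let $\bar x$ be its projection onto $\Gamma_i$, and fix a large $R$. We distinguish three ranges of $r$.
\begin{itemize}
\item For $r\leq\rho/R$ we have $|\GG_{\Omega_{i+1}}(x,r)|\lesssim r/\rho$.
\item For $\rho/R\leq r\leq R\rho$, the coefficient $\GG_{\Omega_{i+1}}(x,r)$ differs from that of the model at radius $r/\rho$ by $o(1)$ as $\rho\to0$, uniformly in $x$.
\item For $r\geq R\rho$ we have $|\GG_{\Omega_{i+1}}(x,r)-\GG_{\Omega_i}(\bar x,r)|\leq C_i\rho/r$.
\end{itemize}
Taking first $R$ large and then $\rho_i$ small, we obtain
\[
\Sigma_{i+1}\leq\Sigma_i+\epsilon_i^2\beta_i^2+2^{-i},\qquad L_{i+1}\geq(1+\beta_i^2/5)L_i .
\]
Thus $\sup_i\Sigma_i<\infty$ and $L_i\to\infty$.

Let the $\rho_i$ decrease fast enough. Then $\Gamma_i$ converges to a compact set $\Gamma$ of zero area, and all changes from step $i$ onward occur within $3\rho_i$ of $\Gamma_i$. Let $\Omega$ be the set of points outside $\Gamma$ that belong to $\Omega_i$ for all large $i$. It is open, and its boundary consists of $\Gamma$ and the boundaries of the bubbles. By Fatou's lemma, $\int_0^1\GG_\Omega(x,r)^2\frac{dr}r\leq\sup_i\Sigma_i$ for all $x\in\Gamma$.

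Now let $x\in\Gamma$ and $10^3\rho_i\leq r\leq10^3\rho_{i-1}$. In $B(x,4r)$ the curve $\Gamma_i$ is a graph of slope at most $10^{-3}$. So $\partial\Omega\cap B(x,r)$ lies within $r/100$ of a line through $x$, except for the bubbles created at step $i-1$. Those bubbles are sparse, and their total area in $B(x,r)$ is at most $10^{-4}r^2$. Hence $\Omega\cap B(x,r)$ differs from a half-disc by an area of at most $r^2/20$, which gives $|c(x,r)-x|\gtrsim r$. Also $B(x,r)$ contains balls of radius comparable to $r$ in $\Omega$ and in $\R^2\setminus\overline\Omega$.

This proves the corkscrew condition for balls $B(y,r)$ with $y\in\partial\Omega$ and $\dist(y,\Gamma)\leq r/2$. In the remaining case, $y$ lies on a bubble created at some step $i$, and $r\lesssim\rho_i$. That bubble is close to a copy of $\rho_iD_0$ and lies at distance $\gtrsim\rho_i$ from the rest of $\partial\Omega$. So the condition holds there too.

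Finally, let $\mu_i$ be normalized length on $\Gamma_i$. As $\rho_i\to0$, the measure $\mu_{i+1}$ tends weakly to $\mu_i$. So we may arrange that $\mu_i$ converges to a probability measure $\mu$ on $\Gamma$ with
\[
\mu(B(x,r))\leq\mu_{i+1}(B(x,2r))+\rho_i/L_{i+1}\quad\text{for all $x$ and all }r\geq\rho_i .
\]
For $x\in\Gamma$ and $10^3\rho_i\leq r\leq10^3\rho_{i-1}$, the right-hand side is $\lesssim r/L_{i+1}$. Hence $\mu(B(x,r))=o(r)$ uniformly in $x$. It follows that $\mu$ vanishes on sets of finite length, so $\Gamma$ is not of $\sigma$-finite length.
\end{proof}

\end{document}
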